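\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nr}[theorem]{}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Jh}{\mathcal{J}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Minimal dynamics with stabilizers]{Minimal dynamics and
$\mathrm{K}$-theoretic rigidity:\\ actions with stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
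\setcounter{section}{-1}

\begin{abstract}
Let a countable amenable group act minimally and topologically freely on an
infinite, finite-dimensional, compact metrizable space. We show that the crossed
product absorbs the Jiang--Su algebra, and is classified by $\K$-theory and
traces, if almost all stabilizers are virtually abelian or have group
$\Cs$-algebras of finite radius of comparison or bounded nuclear dimension. For
finitely generated virtually metabelian groups this condition is automatic. In
general it cannot be omitted: we construct a uniquely ergodic action of an
elementary amenable group on the Cantor set whose crossed product is simple and
has infinite radius of comparison.
\end{abstract}

\maketitle

\section{Introduction}

The crossed product of a compact metrizable space by a countable amenable group
is simple precisely when the action is minimal and topologically free, the latter
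meaning that only the identity fixes a nonempty open set pointwise. The general
classification theorems for these algebras have so far required more, namely that
almost all stabilizers be trivial. Here we allow a large class of stabilizers,
and we show that arbitrary ones cannot be allowed.

Say that an action of $G$ on $X$ has \emph{tame stabilizers} if there is
$d\in\mathbb N$ such that, for every invariant Borel probability measure $\mu$
and $\mu$-almost every $x$, the stabilizer $G_x$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $G_x$ is virtually abelian (of any rank, finite or infinite);
\item[(b)] $\Cs(G_x)$ has finite radius of comparison;
\item[(c)] $\dimnuc \Cs(G_x)\le d$.
\end{enumerate}
Locally finite groups satisfy (b), and the $\Cs$-algebra of a virtually
polycyclic group has finite nuclear dimension \cite{EW}.

\begin{theorem}\label{main}
Let $\Ch$ be the class of crossed products $\Ch(X)\rtimes G$ such that
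\begin{enumerate}
\item[(i)] $G$ is a countable amenable group and $X$ is an infinite,
finite-dimensional, compact metrizable space;
\item[(ii)] the action is minimal and topologically free, with tame stabilizers.
\end{enumerate}
For $A,B\in\Ch$, every isomorphism between the Elliott invariants of $A$ and $B$
is induced by a $*$-isomorphism. If projections separate traces in $A$ and in
$B$, the same holds for every unit-preserving graded ordered isomorphism
$\K_*(A)\to\K_*(B)$.
\end{theorem}

For $G=\mathbb Z$ the action is free, and the last assertion is the main theorem
of Toms and Winter \cite{TW}. Their result has been extended in two directions.
For $\mathbb Z$, Elliott and Niu \cite{EN} weakened finite-dimensionality to mean
dimension zero, which is now known to be optimal \cite{OA1}. For free actions on
finite-dimensional spaces, a line of work including \cite{KS,KN} was completed by
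Glasner and Liu \cite{GL}, who treat all amenable groups. Gardella, Geffen,
Gesing, Kopsacheilis and Naryshkin \cite{GGGKN} carried the underlying tower
methods over to essentially free actions, that is, those with almost all
stabilizers trivial.

Joseph \cite{Jos} discovered that a minimal, topologically free action of an
amenable group need not be essentially free. His examples are profinite actions
of wreath products, with stabilizers in the abelian base group. They were shown
to be classifiable in \cite{GGGKN} and by Hirshberg and Wu \cite{HW}, using their
particular structure. Theorem~\ref{main} contains these examples and all
essentially free actions on finite-dimensional spaces. As in \cite{TW}, the main
task is to prove absorption of the Jiang--Su algebra $\Zh$.

\begin{theorem}\label{zstab}
Every $A\in\Ch$ has strict comparison, satisfies $A\otimes\Zh\cong A$, and has
nuclear dimension at most one.
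\end{theorem}

For some groups, including $\mathbb Z\wr\mathbb Z$, tameness is automatic.

\begin{cor}\label{meta}
Let $G$ be a finitely generated virtually metabelian group acting on an infinite,
finite-dimensional, compact metrizable space $X$. If $\Ch(X)\rtimes G$ is simple,
then it belongs to $\Ch$.
\end{cor}

It has been conjectured that mean dimension zero suffices for $\Zh$-stability for
all minimal, topologically free actions of amenable groups; see the introduction
of \cite{Jos}. This is false, already on the Cantor set.

\begin{theorem}\label{example}
There are a countable, locally virtually abelian group $G$ and a minimal,
topologically free, uniquely ergodic action of $G$ on the Cantor set $X$ such
that $\Ch(X)\rtimes G$ has infinite radius of comparison. This simple nuclear
$\Cs$-algebra is not $\Zh$-stable and has infinite nuclear dimension.
\end{theorem}

So ``virtually abelian'' in (a) cannot be weakened to ``locally virtually
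abelian''. We do not claim that tameness is necessary for $\Zh$-stability, and
the group in Theorem~\ref{example} is not finitely generated.

Rokhlin towers covering most of the space are not available to us. The fixed
point set of a group element may have positive measure although it is nowhere
dense, so that a finite piece of one orbit need not be reproduced in nearby
orbits. We therefore solve the comparison problem for one invariant measure at a
time, in matrix algebras over the $\Cs$-algebras of subgroups of the stabilizers.
The solutions are then glued by a minimum cut argument which uses no freeness.
This argument plays the role of the complemented partitions of unity of
\cite{CETWW}, whose dynamical forms were established for free actions in
\cite{KS,KLTV} and for principal groupoids in \cite{Lu}. We rely on several
recent preprints, notably \cite{GL} and the solution of the Toms--Winter
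conjecture; the statements used are listed in \ref{quoted}.

Section 1 contains preliminaries. Section 2 estimates the size of stabilizers
along finite pieces of orbits, and Section 3 gives the gluing argument. Theorem
\ref{zstab} is proved in Section 4, Theorem \ref{main} and Corollary \ref{meta}
in Section 5, and Theorem \ref{example} in Section 6.

\section{Preliminaries}

\begin{nr}\label{notation}
Until the end of Section 4, $G$ is a countable amenable group acting minimally
and topologically freely on an infinite, finite-dimensional, compact metrizable
space $X$. All orbits are infinite, $X$ has no isolated points, and by Baire's
theorem the points with trivial stabilizer are dense. Let $\Mh$ be the compact
set of invariant Borel probability measures. Let $\Jh$ be the $G$-invariant
algebra of Borel sets whose boundaries are null for all $\mu\in\Mh$. For
$E\in\Jh$ the function $\mu\mapsto\mu(E)$ is continuous. If a closed set has
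measure less than $\delta$ for all $\mu\in\Mh$ then, by compactness of $\Mh$, so
does one of its closed neighbourhoods.

The algebra $A=\Ch(X)\rtimes G$ is simple \cite{AS}, nuclear and non-elementary,
and it has tracial states. We regard it as a subalgebra of
$\Bh=\mathrm B(X)\rtimes G$, where $\mathrm B(X)$ denotes the bounded Borel
functions. Full and reduced crossed products agree, by amenability. The
representations of $\Bh$ on $\ell^2(G)$ given by
\[
\pi_x(f)\delta_g=f(gx)\delta_g,\qquad \pi_x(u_s)\delta_g=\delta_{sg}\qquad(x\in X)
\]
are jointly faithful. An element $\sum_{g\in K}c_gu_g$ with $K$ finite is
\emph{finitely supported}, with support in $K$. Functions on $X$ act diagonally
on $\M_l(\Bh)$.

We write $\precsim$ for Cuntz subequivalence and
$d_\tau(a)=\lim_n\tau(a^{1/n})$. Quasitraces on nuclear algebras are traces
\cite{Haa}. For a unital nuclear $\Cs$-algebra $D$ with traces, the radius of
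comparison $\rc(D)$ is the infimum of those $r>0$ such that $a\precsim b$ whenever
$a,b\in\M_\infty(D)_+$ satisfy $d_\tau(a)+r<d_\tau(b)$ for all $\tau\in\T(D)$.
Clearly $\rc(\M_N(D))=\rc(D)/N$. We use the elementary properties of $\precsim$
freely (see \cite{Ror92}), among them
\begin{equation}\label{cutdown}
(a-\epsilon)_+\precsim(faf-\epsilon)_+\oplus(1-f^2)
\qquad(a\ge0,\ 0\le f\le1,\ \epsilon\ge0),
\end{equation}
which follows from $a=a^{1/2}f^2a^{1/2}+a^{1/2}(1-f^2)a^{1/2}$.

For $m\ge0$, say that $D$ has property $(\mathrm C_m)$ if
$a\precsim b_0\oplus\dots\oplus b_m$ whenever $a,b_j\in\M_\infty(D)_+$ satisfy
$d_\tau(a)<d_\tau(b_j)$ for all $j$ and all $\tau\in\T(D)$. For simple $D$,
property $(\mathrm C_0)$ is strict comparison.
\end{nr}

\begin{nr}\label{quoted}
We shall use the following theorems.
\begin{enumerate}
\item[(Q1)] \cite[Theorem A]{GL} Let a countably infinite amenable group act on a
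compact zero-dimensional Hausdorff space, not necessarily freely or minimally. If
clopen sets $E,E'$ satisfy $\nu(E)<\nu(E')$ for all invariant probability
measures $\nu$, then $E$ has a finite clopen partition whose pieces have pairwise
disjoint translates in $E'$.
\item[(Q2)] \cite{OA2,EHSSTW} A unital, simple, separable, nuclear,
non-elementary $\Cs$-algebra with strict comparison is $\Zh$-stable. It then has
nuclear dimension at most one \cite{CETWW}.
\item[(Q3)] \cite[Theorem A]{Thi} If $D$ is unital, simple and non-elementary
with $\T(D)\neq\emptyset$, then every strictly positive continuous affine
function on $\T(D)$ is a uniform limit of functions $\tau\mapsto d_\tau(a)$ with
$a\in\M_\infty(D)_+$.
\item[(Q4)] \cite{Rob} If $\dimnuc D\le m$, then $\Cu(D)$ has
\emph{$m$-comparison}: $x\le y_0+\dots+y_m$ whenever for each $j$ there is $k$
with $(k+1)x\le ky_j$.
\item[(Q5)] \cite{APTV} Suppose that $\Cu(D)$ has $m$-comparison, and that there
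is $n$ such that for all $x'\ll x$ and $N\ge1$ some $y$ satisfies $Ny\le x$ and
$x'\le(n+1)(N+1)y$. Then $D$ is pure, and in particular has strict comparison.
\end{enumerate}
\end{nr}

\begin{lemma}\label{groups}
Let $H$ be a countable amenable group.
\begin{enumerate}
\item[(i)] If $H$ is finitely generated and virtually abelian, of Hirsch length
$h$, then $\rc(\Cs(H))\le h/2$.
\item[(ii)] If $\dimnuc\Cs(H)\le d$, then $\M_N(\Cs(H))$ has $(\mathrm C_d)$ for
every $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a normal subgroup $\mathbb Z^h$ of finite index. Then $\Cs(H)$ is
subhomogeneous, and $\Ch(\mathbb T^h/H)$ is a central subalgebra with
finite-dimensional fibres. The locally compact metrizable space of classes of
$k$-dimensional irreducible representations thus maps continuously and
finite-to-one into the $h$-dimensional space $\mathbb T^h/H$, so it has dimension
at most $h$. By \cite[Theorem 2.16]{Phi}, $\Cs(H)$ has a recursive subhomogeneous
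decomposition with base spaces of dimension at most $h$. Such an algebra has
radius of comparison at most $h/2$ by \cite[Theorem 5.1]{Tom}.

(ii) Every nonzero quotient of $\Cs(H)$ has a tracial state, obtained by
averaging a state over conjugation by $H$. Hence elements $b_j$ as in
$(\mathrm C_d)$ are full. Let $\epsilon>0$. For every dimension function $\rho$,
with lower semicontinuous regularization $d_\tau$, we have
$\rho((a-\epsilon)_+)\le d_\tau(a)<d_\tau(b_j)\le\rho(b_j)$. By
\cite[Proposition 2.1]{OPR} it follows that $(k+1)[(a-\epsilon)_+]\le k[b_j]$ for
some $k$. Apply (Q4) and let $\epsilon\to0$.
\end{proof}

The next proposition is needed only to accommodate condition (c). Its
orthogonalization step is in the spirit of \cite{RT}.

\begin{prop}\label{reduction}
A unital, simple, nuclear, non-elementary $\Cs$-algebra $D$ with traces and with
property $(\mathrm C_m)$ has strict comparison.
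\end{prop}

\begin{proof}
Write $\hat x$ for the rank function of $x\in\Cu(D)$ on $\T(D)$; inequalities
between functions are pointwise. If $x'\ll x\ne0$, there is a strictly positive
continuous affine function between $\hat x'$ and $\hat x$. By compactness, a
continuous function strictly below $\hat y$ is strictly below $\hat y'$ for some
$y'\ll y$. Hence $(\mathrm C_m)$ extends to $\Cu(D)$ and implies $m$-comparison.

Put $n=m+1$. Let $y=[b]$, and let $f$ be continuous and affine with
$0<f<\hat y$. By (Q3) there are $a\in\M_\infty(D)_+$ and $\eta>0$ such that both
$a$ and $(a-\eta)_+$ have rank strictly between $f/(4n)$ and $f/(2n)$. Then
$[a]\le ny$, so $(a-\eta)_+=\sum_{j=1}^nt_j^*bt_j$ for suitable $t_j$. Set
\[
v=\Big[\sum_{j=1}^nb^{1/2}t_jt_j^*b^{1/2}\Big]\le y .
\]
Each $[t_j^*bt_j]$ lies below both $[a]$ and $v$, whence $f/(4n^2)<\hat v<f/2$.
Choose $w\ll v$ with $\hat w>f/(4n^2)$. By \cite[Lemma 7.1]{RW} there is $z$ with
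$w+z\le y\le v+z$, and then $\hat z>f/2$. Repeating the argument with $(z,f/2)$
in place of $(y,f)$, and so on, we obtain $w_0+\dots+w_m\le y$ with
$\hat w_j>\gamma f$, where $\gamma=2^{-m}/(4n^2)$. Therefore
\begin{equation}\label{weak}
\hat x\le\gamma f\ \text{ and }\ 0<f<\hat y\quad\Longrightarrow\quad x\le y .
\end{equation}

Now let $x'\ll x\neq0$ and $N\ge1$. Choose a continuous affine $f>0$ with
$\hat x'\le2f\le\hat x$, and use (Q3) to find $y$ with
$\gamma f/2<N\hat y<\gamma f$. Then $Ny\le x$ by \eqref{weak}, and
$x'\le n(4/\gamma)Ny$ by $(\mathrm C_m)$. So (Q5) applies.
\end{proof}

Finite-dimensionality of $X$ enters only through the next two lemmas. They adapt
arguments known for free actions (see \cite{KS}); the dimension theory used can
be found in \cite{Eng}.

\begin{lemma}\label{sbp}
The open sets in $\Jh$ form a base for $X$.
\end{lemma}

\begin{proof}
Let $n=\dim X$. Suppose $C$ is compact and $g_0C,\dots,g_nC$ are pairwise
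disjoint. Any map $C\to\mathbb R^{n+1}$ can be perturbed so as to omit $0$. By
Tietze's theorem, those $f\in\Ch(X,\mathbb R)$ for which
$(f\circ g_0,\dots,f\circ g_n)$ omits $0$ on $C$ therefore form a dense open set.
Let $C$ run through the closures of the members of a countable base. We find
that, for generic $f$, the zero set $Z$ meets every orbit in at most $n$ points.
Then $\int_Z|Gx|\,d\mu=\int_X|Z\cap Gx|\,d\mu\le n$ for $\mu\in\Mh$, so
$\mu(Z)=0$. The sets $\{f>0\}$, for such $f$, form a base.
\end{proof}

\begin{lemma}\label{small}
Let $0\ne c\in\M_\infty(A)_+$ and $l\in\mathbb N$. There is $\delta>0$ such that
$f\otimes1_l\precsim c$ for every $f\in\Ch(X)_+$ whose closed support has measure
less than $\delta$ for all $\mu\in\Mh$.
\end{lemma}

\begin{proof}
Passing to a diagonal entry and scaling, we may assume that $c\in A_+$ and
$\|\mathbb E(c)\|=1$, where $\mathbb E:A\to\Ch(X)$ is the canonical expectation.
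Take a finitely supported $c'$ with $\|c-c'\|<1/8$, and a point $x$ with trivial
stabilizer and $\mathbb E(c)(x)>3/4$. A function $0\le k\le1$ with $k(x)=1$ and
sufficiently small support satisfies $kc'k=k^2\mathbb E(c')$. Thus
$h=(k^2\mathbb E(c)-1/4)_+$ is nonzero and $h\precsim c$. Since $\{h>0\}$
contains $l$ disjoint nonempty open sets, we may assume that $l=1$.

Write $C\prec O$ if $C$ is covered by finitely many open sets which have pairwise
disjoint translates in $O$. If $\operatorname{supp}f\prec\{h>0\}$, then a
partition of unity shows that $f\precsim h$. Let $n=\dim X$. Choose disjoint open
sets $O_0,\dots,O_n\subset\{h>0\}$, and nonempty open sets $O_k'$ with
$\overline{O_k'}\subset O_k$. By minimality, $\delta=\min_k\inf_\mu\mu(O_k')$ is
positive. We show by induction on $k$ that a closed set $C$, with $\dim C\le k$
and $\mu(C)<\delta$ for all $\mu\in\Mh$, satisfies $C\prec O_0\cup\dots\cup O_k$.
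The case $k=-1$ is trivial, and the case $k=n$ proves the lemma.

By the countable sum theorem $\dim GC\le k$. Hence $X$ has a countable
$G$-invariant base of open sets $U$ with $\dim(\partial U\cap GC)\le k-1$. Let
$\mathcal A$ be the algebra of sets generated by this base, and $Y$ its Stone
space. An invariant probability measure $\nu$ on $Y$ pushes forward, under the
natural map $Y\to X$, to some $\mu\in\Mh$ with
$\mu(\operatorname{int}E)\le\nu(E)\le\mu(\overline E)$ for $E\in\mathcal A$.
Choose open sets $E,E'\in\mathcal A$ with $C\subset E$,
$\mu(\overline E)<\delta$ for all $\mu\in\Mh$, and $O_k'\subset E'\subset O_k$.
By (Q1), $E$ splits into finitely many sets $E_i\in\mathcal A$ with disjoint
translates in $O_k$. Their interiors cover $C$ except for the closed set
$C\cap\bigcup_i\partial E_i$. This set has dimension at most $k-1$, so the
inductive hypothesis applies to it.
\end{proof}

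\section{Stabilizers along finite pieces of orbits}

\begin{nr}\label{tiles}
Fix $\mu\in\Mh$. After discarding an invariant null set, the orbit equivalence
relation is an increasing union of Borel equivalence relations $R_n$ with finite
classes \cite{CFW}. We call the $R_n$-class $T_n(x)$ of $x$ a \emph{tile}. Write
$\Av_n\varphi(x)$ for the average of $\varphi$ over $T_n(x)$. For bounded Borel
$\varphi$, the reverse martingale theorem shows that $\Av_n\varphi$ converges
almost everywhere to the conditional expectation of $\varphi$ onto the invariant
sets. So if bounded Borel functions $\varphi_m$ decrease to $0$ almost
everywhere, then
\begin{equation}\label{mart}
\lim_m\lim_n\Av_n\varphi_m=0,\quad\text{and hence}\quad
\lim_n\Av_n\varphi_n=0,\qquad\text{almost everywhere.}
\end{equation}
For finite sets $T\subset X$ and $K\subset G$ put $T^K=\{y\in T:Ky\subset T\}$.
Applying \eqref{mart} to the indicator functions of
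$\{y:Ky\not\subset T_n(y)\}$ gives
\begin{equation}\label{folner}
|T_n(x)^K|/|T_n(x)|\longrightarrow1
\quad\text{for almost every $x$ and every finite $K$.}
\end{equation}

Let $T\subset Gx$ be finite. A subgroup $H\le G_x$ \emph{carries} $(T,K)$ if
there is a map $\sigma:T\to G$ with $\sigma(y)x=y$ such that
\begin{equation}\label{loops}
\sigma(ky)^{-1}k\sigma(y)\in H\qquad\text{whenever }k\in K\text{ and }y,ky\in T.
\end{equation}
The group $G_x$ itself always does. Given $H$ and $\sigma$, the elements
\[
u_{\sigma(y)}u_h1_{\{x\}}u_{\sigma(z)}^*\qquad(y,z\in T,\ h\in H)
\]
span a dense subspace of a $\Cs$-subalgebra $D\cong\M_{|T|}(\Cs(H))$ of
$1_T\Bh1_T$. Indeed, $h\mapsto\pi_x(u_h1_{\{x\}})$ is a multiple of the regular
representation of $H$. The diagonal matrix units of $D$ are the $1_{\{y\}}$. By
\eqref{loops}, $D$ contains $1_Tc1_T$ for every $c\in\Bh$ with support in $K$.
\end{nr}

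A virtually abelian stabilizer may have infinite rank. We show that topological
freeness nevertheless forces the rank seen by a tile to be small compared with
the size of the tile.

\begin{prop}\label{rank}
For almost every $x$ such that $G_x$ is virtually abelian, and every finite
$K\subset G$, there are finitely generated subgroups $H_n\le G_x$ carrying
$(T_n(x),K)$ whose Hirsch lengths are $o(|T_n(x)|)$.
\end{prop}

\begin{proof}
For $y\in X$, let $\Lambda_y$ be the centre of the group of those elements of
$G_y$ which have finite conjugacy class in $G_y$. It is abelian,
$\Lambda_{gy}=g\Lambda_yg^{-1}$, and the sets $X_t=\{y:t\in\Lambda_y\}$ are
Borel. If $G_y$ has an abelian subgroup $\Lambda$ of finite index, then
$\Lambda_y$ has finite index as well: it contains the intersection of $\Lambda$
with the centralizers of finitely many elements with finite conjugacy class.

\smallskip\noindent{\sc Step 1.}
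\emph{Let $t\in G$ have infinite order, and let $C_t$ be its centralizer in $G$.
Then $C_ty$ is infinite for almost every $y\in X_t$.}

Otherwise $Y=\{y\in X_t:|C_ty|\le N\}$ has positive measure for some $N$. Choose
a maximal set $F\subset G$ such that the sets $fY$, $f\in F$, are disjoint up to
null sets. It is finite. Given $g\in G$, there are $f\in F$ and
$z\in fY\cap gY$. Both $ftf^{-1}$ and $gtg^{-1}$ lie in the abelian group
$\Lambda_z$, so $ftf^{-1}\in gC_tg^{-1}$. The orbits of $gC_tg^{-1}$ through
points of $gY$ have at most $N$ elements, so $ft^{N!}f^{-1}$ fixes $gY$
pointwise. Thus the dense set $GY$ is covered by the fixed point sets of the
finitely many nontrivial elements $ft^{N!}f^{-1}$. These sets are closed and
nowhere dense, a contradiction.

\smallskip\noindent{\sc Step 2.}
Let $G_x$ be virtually abelian, and put $J=[G_x:\Lambda_x]$. For finite
$L\subset G$, let $N_{L,n}\le\Lambda_x$ be generated by
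\[
\{g^{-1}tg:\ t\in L,\ g\in G,\ gx\in T_n(x)\cap X_t\}.
\]
This subgroup is normal in $G_x$. \emph{For almost every such $x$, its
torsion-free rank is $o(|T_n(x)|)$.}

Only elements $t$ of infinite order contribute to the rank. If $g'x\in C_tgx$,
then $g'\in C_tgh$ for some $h\in G_x$, and so $g'^{-1}tg'=h^{-1}(g^{-1}tg)h$.
Each $C_t$-orbit meeting $T_n(x)\cap X_t$ therefore contributes at most $J$
generators. The number of these orbits is $|T_n(x)|\,\Av_n\varphi_n(x)$, where
\[
\varphi_n(y)=1_{X_t}(y)/|T_n(y)\cap C_ty|.
\]
By Step 1 these functions decrease to $0$ almost everywhere, and \eqref{mart}
gives the claim.

\smallskip\noindent{\sc Step 3.}
Fix $m\in\mathbb N$ and a finite set $L_0\subset G$. Call an $R_m$-class $S$
\emph{short} if $S\subset L_0y$ for all $y\in S$. Call $y$ \emph{bad} if
$Ky\not\subset T_m(y)$ or $T_m(y)$ is not short. Put $W=L_0^{-1}KL_0$ and
$L=W^{-1}W$.

Let $n\ge m$ and $T=T_n(x)$. For each $R_m$-class $S\subset T$, choose $g_S$ with
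$y_S=g_Sx\in S$. For $y\in S$ put $\sigma(y)=\rho(y)g_S$, where $\rho(y)y_S=y$,
and where $\rho(y)\in L_0$ if $S$ is short. Let $H$ be generated by the elements
in \eqref{loops}. If $y\in S$ is not bad, each corresponding generator has the
form $g_S^{-1}tg_S$ with $t\in W\cap G_{y_S}$. Two such elements $t$ in the same
coset of $\Lambda_{y_S}$ differ by an element of $L\cap\Lambda_{y_S}$, so they
give the same generator modulo $N_{L,n}$. The image of $H$ in $G_x/N_{L,n}$ is
thus generated by at most
\[
p=J\cdot\#\{R_m\text{-classes in }T\}+|K|\cdot\#\{\text{bad points in }T\}
\]
elements. This image has an abelian subgroup of index at most $J$, which is
generated by at most $Jp$ elements. So the Hirsch length of $H$ is at most
$\operatorname{rank}N_{L,n}+Jp$.

Let $h_n$ be the least Hirsch length of a finitely generated group carrying
$(T_n(x),K)$. By Step 2,
\[
\limsup_n\frac{h_n}{|T_n(x)|}\le
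\lim_n\Av_n\Big(\frac{J^2}{|T_m(\cdot)|}+J|K|\,1_{\{\text{bad points}\}}\Big)(x).
\]
Let $L_0$ increase to $G$ along a sequence, and then let $m\to\infty$. By
\eqref{mart}, the right side tends to $0$ almost everywhere.
\end{proof}

\section{Gluing over invariant measures}

The following lemma makes one almost invariant choice between two sets which is
nearly optimal for all invariant measures at once. The proof uses the classical
submodularity of cut functions: local minimizers can be united at no cost, so
they never have to be made disjoint.

\begin{lemma}\label{cut}
Let $E_1,E_2\in\Jh$, let $K\subset G$ be finite, and let $\delta>0$. There is
$P\in\Jh$ such that, for every $\mu\in\Mh$,
\[
\mu(P\setminus E_1)+\mu(P^c\setminus E_2)+\sum_{k\in K}\mu(P\sd kP)
\le\min\{\mu(E_1^c),\mu(E_2^c)\}+\delta .
\]
\end{lemma}

\begin{proof}
Put $f=1_{E_2}-1_{E_1}$. Subtracting $\mu(E_2^c)$ from both sides, we see that we
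must arrange
\begin{equation}\label{goal}
\int_Pf\,d\mu+\sum_{k\in K}\mu(P\sd kP)\le\min\Big\{0,\int f\,d\mu\Big\}+\delta .
\end{equation}
For $x\in X$ and finite $S\subset G$, define the cost
\[
w_x(S)=\sum_{g\in S}f(gx)+\sum_{k\in K}|S\sd kS| .
\]
Then $w_x(\emptyset)=0$ and $w_x(Sh)=w_{hx}(S)$, and
$w_x(S\cup S')+w_x(S\cap S')\le w_x(S)+w_x(S')$.

Choose a finite $F\subset G$ with $\sum_{k\in K}|F\sd kF|<\delta|F|$, and order
its subsets. Let $S(x)$ be the first subset of $F$ which minimizes $w_x$. It
depends only on $(f(gx))_{g\in F}$, so
\[
P=\bigcup_{g\in F}g\,\{x:g\in S(x)\}
\]
belongs to $\Jh$. Comparing $S(x)$ with $\emptyset$ and with $F$ gives
\begin{equation}\label{onetile}
\frac1{|F|}\int w_x(S(x))\,d\mu(x)\le\min\Big\{0,\int f\,d\mu\Big\}+\delta
\qquad(\mu\in\Mh).
\end{equation}

Fix $x$ and put $S_h=S(hx)h$ for $h\in G$. Then $P_x:=\{g:gx\in P\}$ equals
$\bigcup_hS_h$. The set $S_h$ minimizes $w_x$ among the subsets of $Fh$, so for
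every finite $Q\subset G$,
\[
w_x(Q\cup S_h)\le w_x(Q)+w_x(S_h)-w_x(Q\cap S_h)\le w_x(Q).
\]
Let $W\subset G$ be finite, and put $U_x=\bigcup_{h\in W}S_h$. Adding the sets
$S_h$ one at a time shows that $w_x(U_x)\le w_x(Q)$ for every $Q\subset U_x$.

The function $N=\sum_{h\in W}1_{S_h}$ on $G$ is bounded by $|F|$. Its level sets
$Q_j=\{N\ge j\}$, $1\le j\le|F|$, are contained in $U_x$ and satisfy
$\sum_j1_{Q_j}=N$ and
\[
\sum_j|Q_j\sd kQ_j|=\sum_{g\in G}|N(g)-N(k^{-1}g)|\le\sum_{h\in W}|S_h\sd kS_h| .
\]
Consequently
\[
|F|\,w_x(U_x)\le\sum_jw_x(Q_j)\le\sum_{h\in W}w_x(S_h)=\sum_{h\in W}w_{hx}(S(hx)).
\]
By invariance of $\mu$ and \eqref{onetile}, $|W|^{-1}\int w_x(U_x)\,d\mu(x)$ is
at most the right side of \eqref{goal}.

Now let $W$ run through a left F\o lner sequence. The sets $U_x$ and $P_x\cap W$
can differ only within
$(FW\setminus W)\cup\{g\in W:F^{-1}g\not\subset W\}$, which has $o(|W|)$
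elements. Changing one element of a set changes its cost by at most $1+2|K|$.
Hence, uniformly in $x$,
\[
w_x(U_x)=\sum_{g\in W}\Big(1_Pf+\sum_{k\in K}1_{P\sd kP}\Big)(gx)+o(|W|).
\]
Integrating and dividing by $|W|$ gives \eqref{goal}.
\end{proof}

Fix $a,b\in\M_l(A)_+$ and $\epsilon>0$. A pair $(r,E)$ is
\emph{$\epsilon$-admissible} for $(a,b)$ if
\begin{itemize}
\item $r\in\M_l(\Bh)$ is finitely supported, and its coefficients are continuous
off a closed set which is null for all $\mu\in\Mh$;
\item $E\in\Jh$ and $\|1_E(rbr^*-a)1_E\|<\epsilon$.
\end{itemize}

\begin{prop}\label{glue}
Let $\delta>0$. Suppose that for each $\mu\in\Mh$ there is an
$\epsilon$-admissible pair $(r,E)$ with $\mu(E^c)<\delta/2$. Then there is
$f\in\Ch(X)_+$, whose closed support has measure less than $\delta$ for all
$\mu\in\Mh$, such that
\[
(a-\epsilon)_+\precsim b\oplus(f\otimes1_l)\quad\text{in }\M_\infty(A).
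\]
\end{prop}

\begin{proof}
We first show that, given admissible pairs $(r_1,E_1)$, $(r_2,E_2)$ and
$\delta'>0$, there is an admissible pair $(r,E)$ with
$\mu(E^c)\le\min_i\mu(E_i^c)+\delta'$ for all $\mu\in\Mh$.

Let $\epsilon'<\epsilon$ be the larger of the norms
$\|1_{E_i}(r_ibr_i^*-a)1_{E_i}\|$. Choose $c$, with support in a finite symmetric
set $K$, such that $\|r_1br_2^*-a-c\|<\epsilon-\epsilon'$. Take $P$ from Lemma
\ref{cut}, applied with $\delta'$, and put
\[
r=1_Pr_1+1_{P^c}r_2,\qquad Q_1=E_1\cap P,\qquad
Q_2=E_2\setminus(P\cup KP),\qquad E=Q_1\cup Q_2 .
\]
The lemma gives the required bound for $\mu(E^c)$. View $1_E(rbr^*-a)1_E$ as a
self-adjoint $2\times2$ matrix with respect to $1_{Q_1}$ and $1_{Q_2}$. Its
diagonal entries have norm at most $\epsilon'$. Since $1_{Q_1}c1_{Q_2}=0$, its
off-diagonal entries have norm less than $\epsilon-\epsilon'$. So $(r,E)$ is
admissible.

The condition $\mu(E^c)<\delta/2$ is open in $\mu$. Hence finitely many
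admissible pairs serve all of $\Mh$. Combining them one at a time, we obtain an
admissible pair $(r,E)$ with $\mu(E^c)<\delta$ for all $\mu\in\Mh$. Let $Z$ be
the union of $\overline{E^c}$ and a closed null set off which the coefficients of
$r$ are continuous. Choose $k\in\Ch(X)$ with $0\le k\le1$ which vanishes on $Z$
and equals $1$ off a closed set of measure less than $\delta$ for all
$\mu\in\Mh$. Then $kr\in\M_l(A)$ and $\|(kr)b(kr)^*-kak\|<\epsilon$. Thus
$(kak-\epsilon)_+\precsim b$, and by \eqref{cutdown} we may take $f=1-k^2$.
\end{proof}

\section{$\Zh$-stability}

In this section the stabilizers are tame, with constant $d$. We first verify the
hypothesis of Proposition~\ref{glue}.

\begin{prop}\label{onemeasure}
Let $a,b_0,\dots,b_d\in\M_\infty(A)_+$ be contractions with
$d_\tau(a)<d_\tau(b_j)$ for all $j$ and all $\tau\in\T(A)$. Regard $a$ and
$b=b_0\oplus\dots\oplus b_d$ as elements of some $\M_l(A)$. For all
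$\epsilon,\delta>0$ and $\mu\in\Mh$, there is an $8\epsilon$-admissible pair
$(r,E)$ for $(a,b)$ with $\mu(E^c)<\delta$.
\end{prop}

\begin{proof}
For $s>0$, let $\varphi_s$ be the function which is $0$ on $[0,s]$, is $1$ on
$[2s,\infty)$, and is linear in between. By compactness of $\T(A)$, there are
$\eta,\gamma>0$ with $\tau(\varphi_\epsilon(a))+\gamma<\tau(\varphi_\eta(b_j))$
for all $\tau$ and $j$. Choose finitely supported positive contractions $a',b_j'$
so close to $a,b_j$ that
\begin{equation}\label{gap}
\tau(\varphi_\epsilon(a'))+\gamma<\tau(\varphi_\eta(b_j'))
\qquad(\tau\in\T(A),\ 0\le j\le d),
\end{equation}
and such that $\|a-a'\|<\epsilon$ and $\|b-b'\|<\epsilon\eta$, where
$b'=\bigoplus_jb_j'$. Let $K$ be a finite set containing the supports of $a'$ and
$b'$. We use the tiles of \ref{tiles} for $\mu$.

\smallskip\noindent{\sc Step 1: comparison on a tile.}
Fix $x$ satisfying \eqref{folner}, the conclusion of Proposition~\ref{rank}, and
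one of (a), (b), (c). Almost every $x$ does. Write $T_n=T_n(x)$ and
$p_n=1_{T_n^K}$.

We choose finite sets $K_n$ increasing to $G$, and groups $H_n$ carrying
$(T_n,K_n)$. In cases (b) and (c) take $H_n=G_x$. In case (a), Proposition
\ref{rank}, Lemma \ref{groups}(i) and a diagonal argument allow a choice with
$\rc(\Cs(H_n))=o(|T_n|)$. Let $D_n\cong\M_{|T_n|}(\Cs(H_n))$ be the associated
subalgebras of $\Bh$. Either $\rc(D_n)\to0$ or, by Lemma \ref{groups}(ii), every
$D_n$ has $(\mathrm C_d)$.

Let $\tau_n\in\T(D_n)$ be arbitrary. Then $\tau_n(1_{\{y\}})=1/|T_n|$ for
$y\in T_n$. If $c,c'\in A$ are finitely supported, then $p_ncp_n\in D_n$ for
large $n$. By \eqref{folner}, the element $p_nc(1-p_n)c'p_n$ is unchanged by left
multiplication with the indicator function of a subset of $T_n$ of size
$o(|T_n|)$. Hence $c\mapsto(p_ncp_n)_n$ extends to a unital $*$-homomorphism from
$A$ into the tracial ultraproduct of the $(D_n,\tau_n)$, along any free
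ultrafilter. The limit trace pulls back to a tracial state on $A$. Since the
$\tau_n$ and the ultrafilter were arbitrary, \eqref{gap} implies that for all
large $n$, all $j$ and all $\tau\in\T(D_n)$,
\[
\tau(\varphi_\epsilon(p_na'p_n))+\gamma<\tau(\varphi_\eta(p_nb_j'p_n)).
\]
It follows that
$d_\tau((p_na'p_n-2\epsilon)_+)+\gamma<d_\tau((p_nb_j'p_n-\eta)_+)$. In each of
the three cases we conclude that, for large $n$,
\[
(p_na'p_n-2\epsilon)_+\precsim(p_nb'p_n-\eta)_+\quad\text{in }\M_l(D_n).
\]

So there is $v\in\M_l(D_n)$ with $vv^*=(p_na'p_n-3\epsilon)_+$ and
$v^*v\in\her((p_nb'p_n-\eta)_+)$. Let $\psi(t)=\max\{t,\eta\}^{-1/2}$. The
element $v'=v\psi(p_nb'p_n)$ satisfies $v'=p_nv'p_n$, $\|v'\|^2\le1/\eta$ and
$v'b'v'^*=vv^*$. Approximating $v'$, we see that for large $n$ the tile $T=T_n$
is \emph{good} in the following sense. There is a finite sum
\begin{equation}\label{datum}
r_T=\sum_iq_i\,1_{\{s_ix\}}u_{g_i},\qquad
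q_i\in\M_l(\mathbb Q+\sqrt{-1}\,\mathbb Q),\quad s_ix,\ g_i^{-1}s_ix\in T^K,
\end{equation}
with $\|r_T\|^2<2/\eta$ and $\|r_Tb'r_T^*-1_{T^K}a'1_{T^K}\|<4\epsilon$.
Goodness of $T$ does not depend on the choice of $x\in T$.

\smallskip\noindent{\sc Step 2: assembling the tiles.}
There are only countably many lists $(q_i,s_i,g_i)_i$. For a given list and a
given $n$, the conditions just stated are Borel conditions on $x$, since the
norms can be computed in $\pi_x$, where all matrix coefficients are Borel in $x$.
By Step 1, the measure of the union of the good $R_n$-classes tends to $1$. So
does the measure of $\{y:Ky\subset T_n(y)\}$.

Fix a large $n$ and a Borel transversal for $R_n$. For each good tile use the
first list that works at its point in the transversal. Discard tiles of small
total measure, so that only finitely many lists occur. The union $E_0$ of the
sets $T^K$ over the remaining tiles is Borel, and we can arrange that
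$\mu(E_0)>1-\delta$. Summing the coefficients in \eqref{datum} pointwise over
these tiles defines a finitely supported $r_0\in\M_l(\Bh)$.

For distinct tiles $T,T'$ we have
$1_{T^K}a'1_{T'^K}=1_{T^K}b'1_{T'^K}=0$. In every $\pi_x$, the elements $r_0$ and
$1_{E_0}(r_0b'r_0^*-a')1_{E_0}$ are therefore block diagonal with respect to the
tiles. Their norms are at most $(2/\eta)^{1/2}$ and $4\epsilon$, respectively.
Hence
\[
\|1_{E_0}(r_0br_0^*-a)1_{E_0}\|\le7\epsilon .
\]

\smallskip\noindent{\sc Step 3: passing to an open set.}
By the theorems of Lusin and Tietze, there are a compact set $Z\subset E_0$ with
$\mu(Z)>1-\delta$ and a finitely supported $r\in\M_l(A)$ with $1_Zr=1_Zr_0$. The
self-adjoint element $c=rbr^*-a$ of $\M_l(A)$ satisfies
$\|1_Zc1_Z\|\le7\epsilon$.

We claim that $\|1_Uc1_U\|<8\epsilon$ for some open $U\supset Z$. If not, then
for every such $U$ there is a state $\omega_U$ on $\M_l(\Bh)$ with
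$\omega_U(1_U)=1$ and $|\omega_U(c)|\ge8\epsilon$. As $U$ shrinks, the
restrictions of these states to $\M_l(A)$ have a cluster point $\omega$. It
satisfies $|\omega(c)|\ge8\epsilon$, and its restriction to $\Ch(X)$ is a measure
concentrated on $Z$. Borel functional calculus and the universal property of
$\Bh$ extend the GNS representation of $\omega$ to $\M_l(\Bh)$, and $1_Z$ then
fixes the cyclic vector. Thus $|\omega(c)|\le\|1_Zc1_Z\|\le7\epsilon$, a
contradiction.

By Lemma \ref{sbp} there is $E\in\Jh$ with $Z\subset E\subset U$, and $(r,E)$ is
the required pair.
\end{proof}

\begin{nr}
{\sc Proof of Theorem \ref{zstab}.}
By Proposition \ref{reduction} and (Q2), it is enough to show that $A$ has
$(\mathrm C_d)$. Let $a,b_0,\dots,b_d$ be positive contractions with
$d_\tau(a)<d_\tau(b_j)$ for all $\tau$ and $j$, and let $\epsilon>0$. Put
$\tilde a=(a-\epsilon)_+$. By compactness there is $\gamma>0$ with
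$d_\tau(\tilde a)+\gamma<d_\tau(b_0)$ for all $\tau$.

We set aside a small part of $b_0$ to absorb the error term. The algebra
$\her(b_0)$ is simple and non-elementary, so it contains arbitrarily many
pairwise orthogonal, equivalent, nonzero positive elements. Functional calculus
therefore gives nonzero positive contractions $h,c\in\her(b_0)$ with $hc=c$ and
$d_\tau(h)<\gamma$ for all $\tau$. The element $\tilde b_0=(1-h)b_0(1-h)$ lies in
$\her(b_0)$ and is orthogonal to $c$. Together with \eqref{cutdown}, this gives
\[
\tilde b_0\oplus c\precsim b_0\precsim\tilde b_0\oplus h .
\]
In particular $d_\tau(\tilde a)<d_\tau(\tilde b_0)$ for all $\tau$.

Put $\tilde b=\tilde b_0\oplus b_1\oplus\dots\oplus b_d$, and choose $l$ with
$\tilde a,\tilde b\in\M_l(A)$. Take $\delta$ from Lemma \ref{small} for $c$ and
$l$. Proposition \ref{onemeasure}, with tolerances $\epsilon/8$ and $\delta/2$,
verifies the hypothesis of Proposition \ref{glue} for $(\tilde a,\tilde b)$. With
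the resulting function $f$ we get
\[
(a-2\epsilon)_+\precsim\tilde b\oplus(f\otimes1_l)\precsim\tilde b\oplus c
\precsim b_0\oplus\dots\oplus b_d .
\]
Since $\epsilon$ was arbitrary, $A$ has $(\mathrm C_d)$. \qed
\end{nr}

\begin{nr}
The same proof applies to infinite-dimensional $X$, provided the action has the
small boundary property and dynamical comparison. The first of these is the
conclusion of Lemma \ref{sbp}, and the second replaces the induction in Lemma
\ref{small}.
\end{nr}

\section{Classification by $\K$-theory}

\begin{nr}
{\sc Proof of Theorem \ref{main}.}
The algebras in $\Ch$ are unital, simple, separable and nuclear. They satisfy the
UCT \cite{Tu}, and they are $\Zh$-stable by Theorem \ref{zstab}. For such
algebras, the classification theorem (\cite{GLN,CETWW}; see \cite{CGSTW} for a
complete account) states that every isomorphism of the Elliott invariant
\[
\big(\K_0,\ \K_0^+,\ [1],\ \K_1,\ \T,\ \text{the pairing of $\K_0$ with $\T$}\big)
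\]
is induced by a $*$-isomorphism. This is the first assertion.

Every state on $\K_0(A)$ comes from a trace \cite{BR,Haa}. If projections
separate traces, the map from $\T(A)$ to the state space of $\K_0(A)$ is thus an
affine homeomorphism, and likewise for $B$. A unit-preserving graded ordered
isomorphism of $\K$-theory then extends to an isomorphism of Elliott invariants.
\qed
\end{nr}

Corollary \ref{meta} follows from the next proposition, since simplicity of the
crossed product forces minimality and topological freeness \cite{AS}.

\begin{prop}
Let a finitely generated virtually metabelian group $G$ act minimally and
topologically freely on a compact metrizable space $X$, and let $\mu$ be an
invariant probability measure. Then $G_x$ is virtually abelian for $\mu$-almost
every $x$.
\end{prop}

\begin{proof}
A normal subgroup of finite index splits $X$ into finitely many clopen minimal
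sets, and acts topologically freely on each. So we may assume that $B=[G,G]$ is
abelian. We show that almost all stabilizers are then abelian, using the
following observation.
\begin{itemize}
\item[($\dagger$)] If a subgroup $M$ has finitely many conjugates and has an
orbit with at most $n$ points, then $|M|\le n$.
\end{itemize}
Indeed, the set of $y$ such that $|M'y|\le n$ for some conjugate $M'$ is closed,
invariant and nonempty. It therefore contains a point with trivial stabilizer.

Let $\Sigma$ be the set of $g\in G$ whose fixed point set has positive measure.
Let $g\in\Sigma$, with fixed point set $Y$. The map
$\theta(b)=g^{-1}b^{-1}gb$ is an endomorphism of $B$. Its image $M_g$ is normal
in $G$, because $G/B$ is abelian. For $y\in Y$, the set $\{b\in B:by\in Y\}$ is
the subgroup $\theta^{-1}(G_y\cap B)$. By the mean ergodic theorem, the averages
of $\mu(Y\cap b^{-1}Y)$ along a F\o lner sequence of $B$ have a positive limit.
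Subgroups of infinite index have density zero, so $\theta^{-1}(G_y\cap B)$ has
finite index in $B$ for some $y\in Y$. Then $M_gy$ is finite, and $M_g$ is finite
by ($\dagger$).

The normal subgroup $N$ generated by $B$ and $\Sigma$ contains $G_x$ for almost
every $x$. Since $G/B$ is finitely generated and abelian, $N$ is generated by $B$
and finitely many $g_1,\dots,g_p\in\Sigma$. Modulo the finite normal subgroup
$M_{g_1}\cdots M_{g_p}$, the group $B$ is central in $N$, and $[N,N]$ is
generated by the commutators $[g_i,g_j]$. So $W=[N,N]$ is a finitely generated
abelian normal subgroup of $G$, and it has only countably many subgroups.

The map $x\mapsto G_x\cap W$ is equivariant and takes countably many values. For
almost every $x$, the value $G_x\cap W$ is attained on a set of positive measure,
and so has finitely many conjugates. It is trivial by ($\dagger$). Hence
$[G_x,G_x]\subset G_x\cap W$ is trivial for almost every $x$.
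\end{proof}

\section{A crossed product which is not $\Zh$-stable}

We now prove Theorem \ref{example}. The obstruction is Villadsen's Chern class
argument \cite{Vil}, which Giol and Kerr \cite{GK} first realized dynamically by
using an infinite-dimensional phase space. Here the phase space is
zero-dimensional, and the large tori are duals of subgroups of the stabilizers.
Topological freeness is obtained at a small cost in measure, as in \cite{Jos}.

\begin{nr}\label{construction}
We define finite sets $\Omega_n$ of cardinality $r_n$, and even integers $d_n$,
starting with $r_1=1$ and $d_1=4$. Given $\Omega_n$ and $d_n$, put
$V_n=\M_{r_n}(\Ch(\mathbb T^{d_n}))$, with rows and columns indexed by
$\Omega_n$. Let
\[
G_n\cong\mathbb Z^{d_n}\wr\operatorname{Sym}(\Omega_n)
\]
be the group of monomial matrices in $V_n$ whose nonzero entries are characters
of $\mathbb T^{d_n}$. It is virtually abelian, and it acts transitively on
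$\Omega_n$. Let $N_n$ be the normal subgroup of diagonal matrices whose entries
are $n$th powers of characters. Its index $s_n$ is finite.

Choose $k_n\ge2$ with $s_n/(k_nr_n)<2^{-n}/d_n$, and set
\[
\Omega_{n+1}=(\Omega_n\times\{1,\dots,k_n\})\sqcup G_n/N_n,
\qquad r_{n+1}=k_nr_n+s_n .
\]
Choose an even $d_{n+1}\ge\max\{k_nd_n,\ 2(n+1)r_{n+1}+2\}$. Let
$\chi_1,\dots,\chi_{k_n}:\mathbb T^{d_{n+1}}\to\mathbb T^{d_n}$ be projections
onto disjoint blocks of coordinates. Embed $G_n$ in $G_{n+1}$ by
\[
g\longmapsto\operatorname{diag}\big(g\circ\chi_1,\dots,g\circ\chi_{k_n},
\lambda_n(g)\big),
\]
where $\lambda_n(g)$ is the permutation matrix of $g$ acting on $G_n/N_n$. Fix
$\omega_n\in\Omega_n$, and map $\Omega_{n+1}$ onto $\Omega_n$ by
$(\omega,j)\mapsto\omega$ and $gN_n\mapsto g\omega_n$. This map is
$G_n$-equivariant. Hence the locally virtually abelian group $G=\bigcup_nG_n$
acts on the Cantor set $X=\varprojlim\Omega_n$.

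Since $G_n$ is transitive on $\Omega_n$, the action is minimal, and every
invariant measure is uniform on each $\Omega_n$. So the action is uniquely
ergodic.

Let $g\in G_m$ be nontrivial. Its image in $G_n$ has a diagonal block which is a
copy of $g$, up to relabelling of coordinates. So $g\notin N_n$ for all large
$n$. For such $n$, the element $g$ moves every point of
$G_n/N_n\subset\Omega_{n+1}$, and $G_n/N_n$ maps onto $\Omega_n$. Thus every
cylinder set contains a point moved by $g$, and the action is topologically free.
\end{nr}

\begin{nr}
{\sc Proof of Theorem \ref{example}.}
The algebra $A=\Ch(X)\rtimes G$ is the closure of the increasing union of the
algebras $A_n=\Ch(\Omega_n)\rtimes G_n$. Let $\sigma_n:A_n\to V_n$ be the
$*$-homomorphism which is the inclusion on $G_n$ and sends $\Ch(\Omega_n)$ to the
constant diagonal matrices. Fix $n\ge2$, and for $N>n$ put
$\kappa=k_n\cdots k_{N-1}$. By induction on $N$, the restriction
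$\sigma_N|_{A_n}$ is the direct sum of
\begin{itemize}
\item $\kappa$ pullbacks of $\sigma_n$, along projections of $\mathbb T^{d_N}$
onto disjoint blocks of coordinates, and
\item a representation by constant matrices.
\end{itemize}
With $m=d_n/2$, the choice of the $k_j$ gives
\begin{equation}\label{ratio}
\frac{\kappa r_n}{r_N}=\prod_{j=n}^{N-1}\Big(1-\frac{s_j}{r_{j+1}}\Big)
\ge1-\sum_{j=n}^{N-1}\frac{2^{-j}}{d_j}>1-\frac1m .
\end{equation}

Let $q$ be a projection over $\Ch(\mathbb T^{d_n})=\Ch((\mathbb T^2)^m)$
representing the product of $m$ copies of a line bundle on $\mathbb T^2$ with
nonzero first Chern class. It has rank $m$, and $c_m(q)\ne0$.

Let $a=1_{\{\omega_n\}}\in\Ch(\Omega_n)$. The diagonal matrices in $G_n$ whose
entries equal $1$ away from $\omega_n$ form a copy of $\mathbb Z^{d_n}$ commuting
with $a$. This gives a unital $*$-homomorphism
$\iota:\Ch(\mathbb T^{d_n})\to aA_na$ with
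$\sigma_n(\iota(f))=fe_{\omega_n\omega_n}$. Put $b=\iota(q)\in\M_\infty(A_n)$.
Every tracial state $\tau$ on $A_n$ satisfies $\tau(a)=1/r_n$ and, since $q$ has
constant rank, $\tau(b)=m/r_n$. In particular,
\[
\tau(b)-\tau(a)=(m-1)/r_n\ge n\qquad(\tau\in\T(A)).
\]

Suppose that $a\precsim b$ in $\M_\infty(A)$. Both elements are projections, so
$a$ is equivalent to a subprojection of $b$ in $\M_\infty(A_N)$ for some $N>n$.
Apply $\sigma_N$. The bundle of $\sigma_N(a)$ is trivial, of rank $r_N/r_n$. The
bundle of $\sigma_N(b)$ has rank $mr_N/r_n$, and is the sum of a trivial bundle
and $\kappa$ pullbacks of $q$ along disjoint blocks of coordinates. By the
Whitney and K\"unneth formulas, its Chern class $c_{m\kappa}$ is nonzero.

A complement of $\sigma_N(a)$ in $\sigma_N(b)$ has the same Chern classes as
$\sigma_N(b)$. Its rank is $(m-1)r_N/r_n$, which is less than $m\kappa$ by
\eqref{ratio}. This is impossible. Hence $a\not\precsim b$, and $\rc(A)\ge n$.

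Since $n$ was arbitrary, $\rc(A)=\infty$. A unital, simple, exact, $\Zh$-stable
$\Cs$-algebra has strict comparison \cite{Ror04}, so $A$ is not $\Zh$-stable. By
\cite{Win}, its nuclear dimension is infinite. \qed
\end{nr}

\end{document}
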